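\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\T}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\newcommand{\sH}{\mathsf H}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\Rel}{\operatorname{Rel}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Hur}{\mathrm{Hur}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
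\newtheorem{remark}[theorem]{Remark}

\title[Unstable cohomology of trigonal curves]{Unstable cohomology of the moduli space of trigonal curves and the secondary term for cubic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the rational cohomology of the moduli space $\T_g$ of trigonal curves of genus $g\geq12$ in all degrees below $3g/4+3$. Apart from three tautological classes, it has one class for each integer $m$ with $g<3m\leq g+5$, of degree $2m-1$ and type $\QQ(-m)$. The first unstable class therefore occurs in degree exactly $2\lfloor g/3\rfloor+1$. These one or two odd classes give a cohomological explanation of the negative secondary term of order $X^{5/6}$ in the count of cubic function fields. The proof reduces the inclusion--exclusion over singular points of curves on ruled surfaces to configurations of at most four points, and evaluates what remains along the Maroni stratification.
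\end{abstract}

\maketitle

\section{Introduction}

Let $g\geq5$, and let $\T_g$ denote the moduli stack of smooth connected complex curves of genus $g$ with a map of degree three to a smooth rational curve. This is a smooth Deligne--Mumford stack of dimension $2g+1$. Since the trigonal pencil is unique, its points are the trigonal curves in $\mathcal M_g$. For $g\geq6$ its rational Chow ring is $\QQ[\kappa_1]/(\kappa_1^3)$ \cite{PV,CL}, and Zheng proved that this ring is the whole rational cohomology in degrees below $\lfloor g/4\rfloor$ \cite{Zheng}.

Arithmetic predicts that this description breaks down at a degree linear in $g$. The number of cubic fields of discriminant at most $X$ has a main term of order $X$ and a negative secondary term of order $X^{5/6}$. The secondary term was conjectured by Roberts \cite{Roberts} and established in \cite{BST,TT}. Over $\FF_q(t)$, where cubic fields are trigonal curves, it was found by Zhao \cite{Zhao}; see also \cite{Ahlqvist,Kural}. In the dictionary of Ellenberg, Venkatesh and Westerland \cite{EVW}, main terms come from the stable cohomology of Hurwitz spaces, which is now known in great generality \cite{LL}. This leaves the problem of finding the unstable classes responsible for the secondary term. Chang found such classes for the spaces of \emph{all} cubic algebras, singular ones included, in the cohomology of a Nichols algebra \cite{Chang}. For smooth curves, point counts give only alternating sums. They do not show in which degrees the classes lie, or whether other classes come first and cancel.

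In this paper, we solve this problem by computing the cohomology of $\T_g$ through and beyond the first unstable degrees.

\subsection{Cohomology beyond the stable range}

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $g\geq12$ and $i<3g/4+3$. There is an isomorphism of mixed Hodge structures
$$
H^i(\T_g;\QQ)\cong
\begin{cases}
\QQ(-i/2)&\text{if } i\in\{0,2,4\},\\
\QQ(-m)&\text{if } i=2m-1\text{ with } g<3m\leq g+5,\\
0&\text{otherwise.}
\end{cases}
$$
\end{theorem}

There is one such $m$ when $3$ divides $g$, and there are two otherwise. The corresponding degrees are at most $(2g+7)/3$, so they always lie in the range of the theorem. In particular, we obtain the optimal stable range.

\begin{corollary}
For $g\geq12$, the cohomology of $\T_g$ is tautological in degrees at most $2\lfloor g/3\rfloor$, and $H^{2\lfloor g/3\rfloor+1}(\T_g;\QQ)$ is one dimensional.
\end{corollary}

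\subsection{Comparison with cubic function fields}

Let $\Hur_g$ be the stack of smooth connected genus $g$ triple covers of a fixed $\PP^1$. It is a $\mathrm{PGL}_2$-torsor over $\T_g$.

\begin{corollary}\label{cor:hur}
Let $g\geq12$. In degrees below $3g/4+2$, the cohomology of $\Hur_g$ consists of $\QQ$, $\QQ(-1)$, $\QQ(-3)$, $\QQ(-4)$ in degrees $0,2,5,7$, together with $\QQ(-m)$ in degree $2m-1$ and $\QQ(-m-2)$ in degree $2m+2$ for each $m$ with $g<3m\leq g+5$.
\end{corollary}

In the trace formula, a class $\QQ(-w)$ of degree $i$ contributes $(-1)^iq^{2g+4-w}$. The classes just listed contribute
$$
(q^3-q)\Big(q^{2g+1}+q^{2g}+q^{2g-1}-\sum_{g<3m\leq g+5}q^{2g+1-m}\Big).
$$
With $X=q^{2g+4}$, this is a main term of order $X$ minus a term of order $X^{5/6}$ whose coefficient depends on $g$ modulo $3$. Thus the odd classes account for the size, the sign and the periodicity of the secondary term. We work over $\CC$ throughout and do not reprove the counts over finite fields. We also make no claim that the bound $3g/4+3$ is the largest for which Theorem~\ref{thm:main} holds.

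\subsection{The method}

A trigonal curve is a smooth divisor on a ruled surface. As in the method of Vassiliev \cite{Vassiliev}, applied to moduli of curves in \cite{Tommasi,Zheng}, we resolve the smoothness condition by configurations of singular points. Used on one surface at a time, this method stops near degree $g/4$, where the points no longer impose independent conditions. We go further by dividing configurations according to an invariant that we call their length.

For small length, we show that all linear dependencies among the conditions are carried by a single section of the surface. The tool is a degree count for the discriminant of a dual cubic form, a geometric counterpart of the study of dual forms in \cite{TT,BTT}. For large length, we let the surface vary and partially normalize the curve, so that the singular points become free to move. This is the switching device of \cite{BST}, which appears in \cite{Zhao} as an elementary transformation. Sections~\ref{sec:short} and~\ref{sec:long} show in this way that only configurations of at most four points matter. In Section~\ref{sec:trunc} we compute their contribution. In agreement with Zhao's analysis of the point count, the odd classes arise because the Maroni invariant is bounded above.

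\section{Background and Setup}

\subsection{Conventions}

Cohomology has rational coefficients. All stacks are quotient stacks of finite type over $\CC$. We use compactly supported cohomology of stacks as in \cite{LO}; alternatively, one may replace each stack by the approximations of \cite{Totaro}. Exterior powers are taken in the graded sense.

A space parametrizing unordered configurations of points carries the sign local system $\sgn$. We call it \emph{acyclic} if $H_c^\bullet(-;\sgn)=0$. A space is acyclic if it is stratified by acyclic spaces, or maps to another space with acyclic fibers, or is an affine bundle over an acyclic space. We also use the following consequence of the Leray spectral sequence. If the target of a map has dimension at most $a$, and $H_c^q$ of every fiber vanishes for $q>b$, then $H^q_c$ of the source vanishes for $q>2a+b$.

Throughout, $g\geq12$ and
$$
N:=(g+2)/2,\qquad d:=2g+1=4N-3 .
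$$
Note that $3g/4+3=3(N+1)/2$.

\subsection{Configuration spaces}

Let $\Conf_j(X)$ be the space of $j$-element subsets of a variety $X$. Every point of the big diagonal of $X^j$ is fixed by a transposition, and hence
\begin{equation}\label{eq:conf}
H_c^\bullet(\Conf_j(X);\sgn)\cong\Lambda^jH_c^\bullet(X).
\end{equation}
Consequently the following spaces are acyclic:
\begin{itemize}
\item $\Conf_r(\mathbb A^1)$ for $r\geq2$, and its subvariety of configurations with a given barycenter;
\item $\Conf_r(\PP^1)$ for $r\geq3$;
\item $\Conf_r(P)$ for $r\geq5$, where $P$ is a rational ruled surface.
\end{itemize}

\begin{lemma}\label{lem:gain}
Let $X'\to X$ be a finite \'etale map of smooth curves, where $X'$ has at most three connected components. Let $\Conf_j(X'/X)\subseteq\Conf_j(X')$ be the open set of configurations whose points have distinct images. Then $H^q_c(\Conf_j(X'/X);\sgn)=0$ for $q>(3j+3)/2$.
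\end{lemma}

\begin{proof}
We use induction on $j$. Since $\dim H^2_c(X')\leq3$, equation \eqref{eq:conf} shows that the cohomology of $\Conf_j(X')$ vanishes above degree $\min(2j,j+3)\leq(3j+3)/2$. Stratify the complement of $\Conf_j(X'/X)$ by the number $t\geq1$ of fibers containing at least two points, and by the number of points in these fibers. Those points vary in a family of dimension $t$. Once they are fixed, at most $j-2t$ points remain, and they lie in distinct fibers over $X$ minus $t$ points. By induction, the cohomology of the stratum vanishes above degree $2t+(3(j-2t)+3)/2=(3j+3)/2-t$. The long exact sequence of the open inclusion proves the lemma.
\end{proof}

\subsection{Trigonal curves on ruled surfaces}

Let $\pi\colon P\to\PP$ be a $\PP^1$-bundle over a smooth rational curve. Set $\zeta=\frac12c_1(T_{P/\PP})$ and $z=\frac12c_1(T_\PP)$, so that $\zeta^2=z^2=0$ and $\zeta z=1$ on $P$. Let $L$ be a line bundle of class $3\zeta+Nz$. A section $Z\subset P$ with $Z^2=s$ has class $\zeta+\frac s2z$, and $L\cdot Z=N+\frac32s$.

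If $P$ is the Hirzebruch surface $\FF_n$ with minimal section $E$, then $n\equiv g\pmod 2$ and
$$
V:=\pi_*L\cong\bigoplus_{i=0}^3\mathcal O(k+in),\qquad k:=L\cdot E=N-\tfrac32n .
$$
In particular, $\deg V=4N$. Locally, sections of $V$ are cubic polynomials $f=f_3y^3+f_2y^2+f_1y+f_0$ in a fiber coordinate $y$.

Let $\B$ be the stack of triples $(\PP,P,L)$ with $k\geq0$. It is smooth of dimension $-7$. Its \emph{Maroni strata} $\B_n$, on which $P\cong\FF_n$, are classifying stacks of codimension $\max(n-1,0)$. We write $n_*$ for the largest $n$ that occurs and $k_*\in\{0,1,2\}$ for the corresponding value of $k$. Then
\begin{equation}\label{eq:g}
g=3n_*+2k_*-2,\qquad 4\leq n_*\leq 2N/3 .
\end{equation}

Let $Y\to\B$ be the vector bundle with fiber $H^0(P,L)$. It has dimension $d$. By the structure theorem for triple covers \cite{Miranda,CE}, $\T_g$ is the open substack of $Y$ on which the zero scheme of $f$ is a smooth curve.

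\subsection{The complex of singular points}

For $f\in H^0(P,L)$, let $\Sing f\subseteq P$ be the locus where $f$ vanishes to order at least two. If $f\neq0$, it is a union of isolated points, fibers, and at most one section. In all cases its cohomology is concentrated in even degrees. These loci form a proper family $\sigma\colon\Sing\to Y$.

Represent $R\sigma_*\QQ$ by the direct image $\A$ of the Godement resolution, with unit $1\colon\QQ_Y\to\A$. Define
$$
K:=\Big(\bigoplus_{j\geq0}K^j,\ 1\wedge-\Big),\qquad K^j:=\Lambda^j\A[-j].
$$
The stalk of $K$ at $f$ is the Koszul complex of the element $1\in H^\bullet(\Sing f)$. It is exact unless $\Sing f$ is empty. Thus $K$ is quasi-isomorphic to the extension by zero of $\QQ_{\T_g}$, and only finitely many $K^j$ have cohomology. Let $K^{\leq4}$ be the quotient of $K$ by the terms with $j\geq5$.

For a locally closed substack $Y'\subseteq Y$ and a complex $F$, set
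$$
\sH^i(Y',F):=H_c^{2d-i}(Y';F)^\vee(-d).
$$
Poincar\'e duality gives $\sH^i(Y,K)=H^i(\T_g)$. Let $Y_j$ be the stack of pairs $(f,S)$ with $f\in Y$ and $S\in\Conf_j(\Sing f)$. By \eqref{eq:conf},
\begin{equation}\label{eq:term}
\sH^i(Y,K^j)\ \text{ is dual to }\ H_c^q(Y_j;\sgn),\qquad i=2d-q-j .
\end{equation}

\begin{definition}
The \emph{length} of a finite set $S\subset P$ is
$$
\ell(S):=\sum_F\min(|S\cap F|,2),
$$
where $F$ ranges over the fibers of $\pi$. The \emph{type} of $S$ records, for each $r\geq3$, the number of fibers containing exactly $r$ points of $S$. The type is \emph{trivial} if there are no such fibers.
\end{definition}

The length is determined by $|S|$ and the type, and it can only drop under specialization. Hence $Y_j$ is the union of a closed substack $Y_j^{\mathrm{short}}$, where $\ell(S)<N+2$, and its open complement $Y_j^{\mathrm{long}}$.

\section{Configurations of small length}\label{sec:short}

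Throughout this section we fix a point $(\PP,P,L)$ of $\B$. For a finite set $S\subset P$, let $V_S\subseteq V$ be the subsheaf of sections that are singular at every point of $S$. A fiber containing $1$, $2$, $3$, or at least $4$ points of $S$ contributes $3$, $6$, $7$, or $8$ to the colength of $V_S$. The linear relations among the conditions imposed by $S$ form the space
$$
\Rel(S):=H^1(V_S)^\vee=H^0(V_S^\vee\otimes\omega_\PP).
$$
We call $S$ \emph{special} if $\Rel(S)\neq0$. For a section $Z\subset P$, let $V_{S,Z}$ denote the image of $V_S$ in the rank two bundle $V/\pi_*L(-2Z)$.

\subsection{The section of a special configuration}

\begin{lemma}\label{lem:section}
If $S$ is special and $\ell(S)<N+2$, there is a unique section $Z$ with $H^1(V_{S,Z})\neq0$. For this section, $h^1(V_S)=h^1(V_{S,Z})$.
\end{lemma}

\begin{proof}
An element $w\in\Rel(S)$ is a rational section of $V^\vee\otimes\omega_\PP$, and we regard it as a dual binary cubic form. Its discriminant is a rational section of a line bundle of degree $-4N-8$. We bound its poles. Let $w_i$ be the coefficient dual to $f_i$, and let $x$ be a local coordinate on $\PP$.

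Suppose that the fiber $x=0$ contains one point of $S$, at $y=0$. Then $V_S$ is defined by $x^2\mid f_0$ and $x\mid f_1$, so $w_0,w_1,w_2,w_3$ have poles of order at most $2,1,0,0$. The discriminant is a combination of
$$
w_0^2w_3^2,\quad w_0w_1w_2w_3,\quad w_0w_2^3,\quad w_1^3w_3,\quad w_1^2w_2^2,
$$
and therefore has a pole of order at most $4$. At any other fiber meeting $S$ we have $x^2V\subseteq V_S$, so the pole has order at most $8$. The total pole order is at most $4\ell(S)<4N+8$. Hence the discriminant of $w$ vanishes identically.

This holds for all $w\in\Rel(S)$, and hence on the span of $\Rel(S)$ over the function field of $\PP$. By Bertini's theorem, the members of a linear system of singular binary cubics have a common repeated root. A nonzero cubic has at most one repeated root, so this root is unique and is defined over the function field. It gives a section $Z$. Finally, a dual cubic has a repeated root along $Z$ exactly when it annihilates $\pi_*L(-2Z)$. Thus $\Rel(S)=H^0(V_{S,Z}^\vee\otimes\omega_\PP)$, and the corresponding space for any other section is zero.
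\end{proof}

\begin{lemma}\label{lem:local}
Let $Z$ be any section.
\begin{enumerate}
\item The sheaf $V_{S,Z}$ depends on the points of $S\setminus Z$ in a given fiber $F$ only through their number and their barycenter in the affine line $F\setminus Z$.
\item If every fiber contains at most one point of $S\setminus Z$, and $m=|S\cap Z|$, then there is an exact sequence
$$
0\to\mathcal O(b)\to V_{S,Z}\to\mathcal O(a)\to0,\qquad a=N+\tfrac32Z^2-2m,\quad b=N+\tfrac12Z^2-m .
$$
If $m\leq2N$, then $h^1(V_{S,Z})=h^1(\mathcal O(a))+h^1(\mathcal O(b))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose coordinates with $F=\{x=0\}$ and $Z=\{y=\infty\}$. Then $V_{S,Z}$ is the sheaf of pairs $(f_3,f_2)$ that extend to a section of $V_S$. The point $F\cap Z$, if it lies in $S$, imposes $x^2\mid f_3$ and $x\mid f_2$. Let $y_1,\dots,y_r$ be the other points of $S\cap F$. If $r\leq1$, their conditions can be solved for $f_1$ and $f_0$, so they impose nothing. If $r\geq2$, they force $f$ to vanish on $F$, and they force $f/x$ to vanish at each $y_i$. This imposes $x\mid f_3$ and $x\mid f_2$. It imposes nothing more if $r=2$. If $r=3$, it also imposes
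$$
(y_1+y_2+y_3)f_3'(0)+f_2'(0)=0,
$$
and if $r\geq4$ it imposes $x^2\mid f_3$ and $x^2\mid f_2$. This proves (1) and the exact sequence in (2), since $f_3$ and $f_2$ are sections of $L|_Z$ and $L(-Z)|_Z$. Finally, $3b=a+2N-m$. If $m\leq 2N$, then either $a<0$ or $b\geq0$, and so the connecting homomorphism vanishes.
\end{proof}

\subsection{Acyclicity}

For a locally closed subset $\Sigma\subseteq\Conf_j(P)$, let $I(\Sigma)$ be the variety of pairs $(f,S)$ with $S\in\Sigma$ and $f\in H^0(V_S)$.

\begin{proposition}\label{prop:short}
Let $\Sigma\subseteq\Conf_j(P)$ be the locus of configurations of a fixed type, of length less than $N+2$, and let $\Sigma^{\mathrm{sp}}\subseteq\Sigma$ be the closed subset of special configurations.
\begin{enumerate}
\item If $j\geq5$, or the type is nontrivial, or $k\geq3$, then $\Sigma^{\mathrm{sp}}$ and $I(\Sigma^{\mathrm{sp}})$ are acyclic.
\item If $j\geq5$ or the type is nontrivial, then $\Sigma$ and $I(\Sigma)$ are acyclic.
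\end{enumerate}
In particular, $Y_j^{\mathrm{short}}$ is acyclic for every $j\geq5$.
\end{proposition}

\begin{proof}
The quotients $V/V_S$ form a vector bundle over $\Sigma$. Since $H^1(V)=0$, the spaces $\Rel(S)$ form a closed subset of its dual bundle. Suppose that special configurations $S_t$, with sections $Z_t$ of fixed class, converge to $S\in\Sigma$, and that $Z_t$ converges to a divisor consisting of a section $Z$ and some fibers. A limit of normalized relations is a nonzero relation for $S$ with a repeated root along $Z$. Thus $Z$ is the section of $S$. It follows that the subsets of $\Sigma^{\mathrm{sp}}$ on which $Z^2$ is constant are locally closed, and that $Z$ depends continuously on $S$ along each of them.

Stratify these subsets further by $h^1(V_S)$ and by the numbers of points on and off $Z$ in the various fibers. Over each stratum, $I(\Sigma)$ is a vector bundle. For (1), it therefore suffices to show that each stratum is acyclic.

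First suppose that some fiber contains at least two points off $Z$. In every such fiber, replace the points off $Z$ by their barycenter, and remember $Z$. By Lemmas~\ref{lem:section} and~\ref{lem:local}(1), whether $S$ lies in the stratum depends only on the resulting data. The fibers of this map are products of configuration spaces of at least two points on a line with given barycenter, and these are acyclic.

Otherwise the type is trivial and $j=\ell(S)<N+2$. By Lemma~\ref{lem:local}(2), $h^1(V_{S,Z})$ depends only on $Z^2$ and $m=|S\cap Z|$. We may therefore merge the remaining strata with given $Z^2$ and $m$. For fixed $Z$, the result is the product of $\Conf_m(Z)$ with an affine bundle over $\Conf_{j-m}(\PP)$. This is acyclic unless $m\leq2$ and $j-m\leq2$, which forces $j\leq4$. If in that case $k\geq3$, then $a\geq k-4\geq-1$ and $b\geq0$ in Lemma~\ref{lem:local}(2), so the stratum is empty. This proves (1).

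For (2), observe that the locus of any nontrivial type is acyclic, whatever its length, because the $r\geq3$ points in a fiber range over $\Conf_r(\PP^1)$. If $j\geq5$, then $\Conf_j(P)$ is acyclic, and hence so is the locus of trivial type. By (1), $\Sigma\setminus\Sigma^{\mathrm{sp}}$ is acyclic. Over this open set $I(\Sigma)$ is a vector bundle, so (2) follows from (1). The last assertion follows by applying (2) to the fibers of $Y_j^{\mathrm{short}}\to\B$.
\end{proof}

\section{Configurations of large length}\label{sec:long}

We now allow the surface to vary. Write $Y_j^{\mathrm{long}}=Y_j'\sqcup Y_j''$, where the cubic form $f$ has nonzero discriminant on the open substack $Y_j'$ and identically zero discriminant on $Y_j''$. We treat the two parts in turn.

\subsection{Generically \'etale covers}

\begin{lemma}\label{lem:dim}
The stack of pairs $(P',C')$, where $C'$ is a divisor of class $3\zeta+N'z$ with nonzero discriminant that contains exactly $\varphi$ distinct fibers, has dimension at most $4N'-3-3\varphi$.
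\end{lemma}

\begin{proof}
Let $P'\cong\FF_n$ and $k'=N'-\frac32n$. If $k'+n<0$, then $f_3=f_2=0$ and the discriminant vanishes. Otherwise the space of cubic forms has dimension
$$
4N'+4+\max(0,-k'-1)\leq4N'+4+\max(0,n-1).
$$
The stack of such surfaces with a line bundle has dimension $-7-\max(0,n-1)$. This gives the bound $4N'-3$ with no condition on the fibers. Removing $\varphi$ fibers replaces $N'$ by $N'-\varphi$, and the fibers depend on $\varphi$ parameters.
\end{proof}

\begin{proposition}\label{prop:etale}
If $2d-q-j<3(N+1)/2$, then $H^q_c(Y_j';\sgn)=0$.
\end{proposition}

\begin{proof}
Consider the pairs $(f,S)$ for which some fiber contained in $\Sing f$ contains $r\geq3$ points of $S$. These points range over $\Conf_r(\PP^1)$ without changing the length, so this locus is acyclic, and we discard it. Every fiber now contains at most three points of $S$. Fix the type, the number $u$ of fibers containing exactly one point, and the number $t$ of fibers containing two or three. On the resulting stratum
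$$
\ell=u+2t\geq N+2,\qquad j\leq u+3t .
$$

Let $C$ be the divisor of $f$. We modify $(P,C,S)$ as follows. If a fiber contains two or three points of $S$, it is a component of $C$. We subtract it from $C$ and keep the points. If a fiber contains one point of $S$, we blow up that point, subtract twice the exceptional curve from the total transform of $C$, and contract the strict transform of the fiber. We replace the point by the image of the contracted curve. The result is a triple $(P',C',S')$ with $S'\subset C'$, where $C'$ has nonzero discriminant and class $3\zeta+N'z$ with $N'=N-\ell/2$. The construction is reversible for any subset $S'\subset C'$ with the same numbers of points in the fibers. It identifies our stratum with a stack of such triples, subject to two conditions. A fiber contained in $C'$ has at most two points of $S'$, and the original surface $P$ satisfies $k\geq0$.

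Let $X\subseteq\PP$ be the largest open set over which $C'$ is finite \'etale. Call a point of $S'$ \emph{free} if it lies over $X$ and is the only point of $S'$ in its fiber. Fix the number $u'\leq u$ of free points, and consider the map that forgets them. If $C'$ contains $\varphi$ fibers, the points on these fibers depend on at most $2\varphi$ parameters. The other points that are not free depend on at most $t$ parameters. By Lemma~\ref{lem:dim}, the target of the map has dimension at most
$$
4N'-3+t=d-2\ell+t .
$$

Before imposing $k\geq0$, each fiber of the map is a configuration space as in Lemma~\ref{lem:gain}. We claim that the condition $k\geq0$ selects a union of its connected components. Indeed, $k<0$ if and only if $C$ contains a section $Z$ with $N+\frac32Z^2<0$. The sections contained in $C$ correspond to those contained in $C'$, and each elementary transformation changes $Z^2$ by $\pm1$ according to whether its center lies on the section. Once the other points are fixed, $Z^2$ therefore depends only on the number of free points on each connected component of the \'etale cover of $X$. This proves the claim.

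By Lemma~\ref{lem:gain}, the cohomology of the stratum vanishes unless $q\leq2(d-2\ell+t)+(3u+3)/2$. In that case
$$
2d-q-j\ \geq\ 4\ell-2t-\tfrac{3u+3}2-(u+3t)\ =\ \tfrac32(\ell-1)\ \geq\ \tfrac32(N+1).\qedhere
$$
\end{proof}

\subsection{Forms with zero discriminant}

\begin{proposition}\label{prop:nonred}
If $2d-q-j<3(N+1)/2$, then $H^q_c(Y_j'';\sgn)=0$.
\end{proposition}

\begin{proof}
We may assume $j\geq N+2$, since otherwise $Y''_j$ is empty. Fix $f$ with zero discriminant. A fiber containing three points of $\Sing f$ is contained in $\Sing f$. Hence every nontrivial type in $\Conf_j(\Sing f)$ is acyclic. The configurations of length less than $N+2$ all have nontrivial type. The fiber of $Y_j''$ over $f$ therefore has cohomology $\Lambda^jH^\bullet(\Sing f)$. This vanishes if $f=0$.

Otherwise the divisor of $f$ is $2Z+Z'+F_1+\dots+F_e$, for sections $Z,Z'$ and fibers $F_i$. Set $s=Z^2$ and $s'=Z'^2$. Then
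$$
2N=2s+s'+2e,\qquad s\geq-2N/3 .
$$
If $\varphi\leq e/2$ fibers are multiple, then $\Sing f$ consists of the union of $Z$ with these fibers and at most $e-2\varphi$ isolated points. Its cohomology has dimension at most $2+e-\varphi$, and $H^2$ has dimension $1+\varphi$. Thus if $\Lambda^jH^\bullet(\Sing f)$ is nonzero in degree $q_0$, then
$$
j+q_0\leq(2+e-\varphi)+(2+2\varphi)\leq4+3e/2 .
$$

The stack of ruled surfaces isomorphic to $\FF_n$ has dimension $-6-\max(0,n-1)$. Sections of self-intersection $s$ form a family of dimension $s+1$, except for the negative section, whose family has dimension $0=(s+1)+(n-1)$. If $Z\neq Z'$, the locus of such $f$ consequently has dimension at most $s+s'+e-4\leq 8N/3-e-4$. Its cohomology satisfies
$$
2d-q-j\ \geq\ (8N-6)-2(8N/3-e-4)-(4+3e/2)\ \geq\ 8N/3-2 .
$$
If $Z=Z'$, then $e\leq2N$ and the locus has dimension at most $s+e-5\leq4N/3-5$. This gives $2d-q-j\geq7N/3$. Both bounds exceed $3(N+1)/2$, since $N\geq7$.
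\end{proof}

By \eqref{eq:term} and Propositions~\ref{prop:short}, \ref{prop:etale} and~\ref{prop:nonred}, we have $\sH^i(Y,K^j)=0$ for $j\geq5$ and $i<3g/4+3$. The long exact sequence of $K\to K^{\leq4}$ gives the following reduction.

\begin{corollary}\label{cor:reduction}
For $i<3g/4+3$, the natural map $\sH^i(Y,K^{\leq4})\to H^i(\T_g)$ is an isomorphism.
\end{corollary}

\section{The truncated complex}\label{sec:trunc}

We compute $\sH^\bullet(Y,K^{\leq4})$ in all degrees. Let $Y^*\subset Y$ be the closed substack over the last Maroni stratum $\B_{n_*}$, and let $Y^\circ$ be its complement, on which $k\geq3$. In this section, polynomial rings are graded by half the cohomological degree.

\subsection{Tautological classes and relations}

Let $\cP\to\PP\to\B$ be the universal family. The projective bundle formula defines classes $\alpha,q_1$ of degree one and $q_0,\gamma$ of degree two on $\B$ by
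$$
z^2=\gamma,\qquad\zeta^2=q_0+q_1z,\qquad c_1(L)=3\zeta+M,\qquad M=\alpha+Nz .
$$
The cohomology of $\cP$ is free over that of $\B$, with basis $1,z,\zeta,z\zeta$. Set $R:=\QQ[\alpha,q_1,q_0,\gamma]$.

For $n>0$, the cohomology of $\B_n$ is the polynomial ring $R_n:=\QQ[\alpha,v,\gamma]$, where $v$ is defined by
$$
\zeta|_E=-\eta,\qquad\eta=v+\tfrac n2z .
$$
Since $\zeta^2=\eta^2$, the map $R\to R_n$ is surjective, and its kernel is generated by $\phi_n:=q_1^2-n^2q_0+n^4\gamma/4$. Similarly $H^\bullet(\B_0)=R/(\phi_0)$, where $\phi_0:=q_1$. The next lemma is an instance of the perfection of the Harder--Narasimhan stratification \cite{AB}.

\begin{lemma}\label{lem:B}
The union $\B_{\leq n}$ of the strata $\B_{n'}$ with $n'\leq n$ has cohomology $R/(\Phi_n)$, where $\Phi_n$ is the product of the corresponding $\phi_{n'}$. The degree of $\Phi_n$ is $n+1$.
\end{lemma}

\begin{proof}
The $\phi_{n'}$ are pairwise nonproportional irreducible polynomials, so the kernel of $R\to H^\bullet(\B_{\leq n})$ is contained in $(\Phi_n)$. The strata have only even cohomology, and $\B_{n'}$ has codimension equal to the degree of the product of the preceding $\phi$'s. Hence $H^\bullet(\B_{\leq n})$ and $R/(\Phi_n)$ have the same Hilbert series, which proves the lemma.
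\end{proof}

Set $M'=M-2z$. The Euler class of the bundle of $1$-jets of $L$ is
$$
\varepsilon=(3\zeta+M)(\zeta+M)(3\zeta+M')=\varepsilon_0+\varepsilon_1\zeta,
$$
where
$$
\varepsilon_1=9\zeta^2+3M^2+4MM',\qquad\varepsilon_0=12M\zeta^2+(3\zeta^2+M^2)M' .
$$
Its four coefficients in the basis $1,z,\zeta,z\zeta$ generate an ideal $J\subset R$. These are the relations in the Chow ring found in \cite{PV,CL}. We include the short calculation that we need.

\begin{lemma}\label{lem:A}
The four coefficients of $\varepsilon$ form a regular sequence, and $A:=R/J$ is $\QQ[\alpha]/(\alpha^3)$. The image of $\gamma$ in $A$ is a nonzero multiple of $\alpha^2$.
\end{lemma}

\begin{proof}
The equation $\varepsilon_1=0$ eliminates $q_0$ and $q_1$. After this substitution,
$$
\varepsilon_0=-\tfrac43M(M+M')(3M+M')=-\tfrac{32}3(\alpha+Nz)\big(\alpha+(N-\tfrac12)z\big)\big(\alpha+(N-1)z\big).
$$
Let $s_1,s_2,s_3$ be the elementary symmetric functions of the positive numbers $N$, $N-\frac12$, $N-1$. The remaining relations are $s_1\alpha^2+s_3\gamma$ and $\alpha^3+s_2\alpha\gamma$. Since $s_1s_2>s_3>0$, the quotient is as stated. It is finite dimensional, so the sequence is regular.
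\end{proof}

The $1$-jets of $f$ give a section of a vector bundle of rank $3j$ on $Y\times_\B\cP^j$, where $\cP^j$ is the fiber power over $\B$. Its zero locus is the $j$-fold fiber power of $\Sing$ over $Y$. Cup product with the pulled back Thom class, followed by projection to the sign representation, defines a map
\begin{equation}\label{eq:thom}
\Lambda^j_{H^\bullet(\B)}H^\bullet(\cP)\longrightarrow\sH^\bullet(Y,K^j).
\end{equation}
The differential between the right hand sides is the alternating sum of the pushforwards that forget a point. By the projection formula, the maps \eqref{eq:thom} intertwine it with contraction by the functional $\beta\mapsto\int_{\cP/\B}\beta\varepsilon$, up to nonzero constants. Thus their source is the Koszul complex of the generators of $J$. A class of polynomial degree $m$ in its $j$-th term has cohomological degree $2m-j$ and type $\QQ(-m)$. The same construction applies over any smooth locally closed substack of $Y$.

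\subsection{The open part}

\begin{proposition}\label{prop:open}
The group $\sH^\bullet(Y^\circ,K^{\leq4})$ consists of $\QQ(-m)$ in degree $2m$ for $m=0,1,2$, and $\QQ(-m)$ in degree $2m-1$ for $m=n_*-1,\ n_*,\ n_*+1$.
\end{proposition}

\begin{proof}
We first show that \eqref{eq:thom} is an isomorphism over $Y^\circ$ for $j\leq4$. This can be checked on the fibers over $\B$. Over the open subset of $\Conf_j(P)$ consisting of nonspecial configurations of trivial type, the $3j$ conditions are independent, and \eqref{eq:thom} is the Thom isomorphism. Since $k\geq3$, Proposition~\ref{prop:short} shows that the complement of this open subset and the incidence variety over the complement are both acyclic. This proves the assertion.

The first page of the spectral sequence for the filtration by $j$ is therefore the Koszul complex of $J$ over $R/(\Phi)$, where $\Phi=\Phi_{n_*-2}$. By Lemma~\ref{lem:A}, its homology is $\Tor^R_\bullet(R/(\Phi),A)$. The degree of $\Phi$ is $n_*-1\geq3$, so $\Phi$ is zero in $A$. Hence $\Tor_0$ is $A$, $\Tor_1$ is $A$ shifted in degree by $n_*-1$, and the other groups vanish. There is no room for further differentials.
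\end{proof}

\subsection{The last Maroni stratum}

In this subsection, write $n=n_*$ and $k=k_*$. Let $W\subset Y^*$ be the open substack on which $f$ has no singular point on $E$. With $E=\{y=\infty\}$, this says that $f_2$ is nonzero at each multiple zero of $f_3$. The coefficients $f_3$ and $f_2$ are sections of line bundles on $E$ with classes
$$
M-3\eta=a_0+kz,\qquad M-\eta=b_0+\delta z,
$$
where $a_0=\alpha-3v$, $b_0=\alpha-v$ and $\delta=N-n/2>0$.

\begin{lemma}\label{lem:W}
The cohomology of $W$ is
$$
R_n/(a_0),\qquad R_n/(a_0^2-\gamma),\qquad R_n/(a_0\rho_1,a_0\rho_2)
$$
for $k=0,1,2$, respectively. Here $\rho_1=\delta a_0+2b_0$ and $\rho_2=a_0^2-4\gamma$.
\end{lemma}

\begin{proof}
Since $\delta>0$, the coefficient $f_2$ has a zero, so $f_3\neq0$ on $W$. The cohomology of $\{f_3\neq0\}$ is the quotient of $R_n$ by the Euler class of the bundle of coefficients $f_3$. This class is $a_0$, $a_0^2-\gamma$, or $a_0\rho_2$. For $k\leq1$ there is no further condition.

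For $k=2$ we must also remove the smooth closed substack $\Omega$ on which $f_3$ has a double zero where $f_2$ vanishes. It is an affine bundle over the complement of the zero section of the line bundle on $E$ formed by the squares vanishing at a given point. This line bundle has class $a_0-2z$. Hence $H^\bullet(\Omega)=R_n[z]/(z^2-\gamma,a_0-2z)=R_n/(\rho_2)$. The class of $\Omega$ is the coefficient of $z$ in
$$
\varepsilon|_E=(a_0+2z)(b_0+\delta z)a_0,
$$
which is $a_0\rho_1$. Since $\rho_1$ is not a zero divisor modulo $\rho_2$, the Gysin map $R_n/(\rho_2)\to R_n/(a_0\rho_2)$ is injective. Its cokernel is $H^\bullet(W)$.
\end{proof}

\begin{proposition}\label{prop:closed}
The group $\sH^\bullet(Y^*,K^{\leq4})$ consists of:
\begin{enumerate}
\item $\QQ(-(n-1))$ in degree $2(n-1)$;
\item $\QQ(-n)$ in degree $2n$, if $k\geq1$;
\item $\QQ(-(n+2))$ in degree $2(n+2)-1$, if $k=2$.
\end{enumerate}
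The classes in \textup{(1)} and \textup{(2)} come from $\sH^\bullet(Y^*,K^0)$.
\end{proposition}

\begin{proof}
Over $Y^*$ there is an exact sequence $0\to\A'\to\A\to\A_E\to0$, in which $\A_E$ records the singular points on $E$ and $\A'$ those off $E$. Filter $K$ by the number $u$ of factors from $\A'$. The graded pieces are $K_E\otimes\Lambda^u\A'[-u]$, where $K_E$ is the Koszul complex of $\A_E$. The complex $K_E$ is quasi-isomorphic to the extension by zero of $\QQ_W$.

The term $\Lambda^m\A_E\otimes\Lambda^u\A'$ computes the cohomology of the pairs $(f,S)$ with $m$ points on $E$ and $u$ points off $E$. Suppose that $u\leq4$. The kernel of $V_S\to V_{S,E}$ contains a subsheaf of full rank isomorphic to
$$
\mathcal O(k+2n-2u)\oplus\mathcal O(k+3n-2u).
$$
Since $n\geq4$, this kernel has no $H^1$, and so $h^1(V_S)=h^1(V_{S,E})$ for every $m$. We now argue as in Proposition~\ref{prop:short}, with $Z=E$. The strata with two points off $E$ in one fiber are acyclic by Lemma~\ref{lem:local}(1). On their complement, $h^1(V_{S,E})$ is constant by Lemma~\ref{lem:local}(2), because $m\leq 2N$ or $a<0$. This complement is the product of $\Conf_m(E)$ with an affine bundle over $\Conf_u(\PP)$. Thus the term is acyclic unless $m\leq2$ and $u\leq2$.

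It follows that $K^{\leq4}$ has the same groups $\sH^\bullet(Y^*,-)$ as the quotient of $K$ by the terms with $u\geq3$. Indeed, both map onto the quotient with $u\leq2$ and $m+u\leq4$, and both kernels are built from acyclic terms. We obtain a spectral sequence whose first page consists of the groups $\sH^\bullet(W,K^u)$ for $u=0,1,2$.

Over $W$, all singular points lie in $\cP\setminus E$, whose cohomology is free on $1$ and $z$. The Thom map therefore gives
$$
H^\bullet(W)\otimes\Lambda^u\langle1,z\rangle\longrightarrow\sH^\bullet(W,K^u).
$$
This is an isomorphism for $u\leq2$. For points in distinct fibers, the conditions can be solved for $f_1$ and $f_0$, on which $W$ imposes nothing. They define an affine subbundle, and we have the Thom isomorphism. Two points in the same fiber range over the acyclic space $\Conf_2(\mathbb A^1)$, and the conditions they impose on $(f_3,f_2)$ do not depend on their positions. So this locus contributes to neither side.

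The first page is thus the Koszul complex over $H^\bullet(W)$ of the two coefficients of $\varepsilon_1=9\eta^2+7M^2-8Mz$, shifted by the codimension $n-1$ of $Y^*$. These coefficients are
$$
9nv+(14N-8)\alpha,\qquad9v^2+7\alpha^2+\big(\tfrac94n^2+7N^2-8N\big)\gamma .
$$
They form a regular sequence in $R_n$ with quotient $\QQ[\alpha]$. In this quotient, $v$ is a negative multiple of $\alpha$ and $\gamma$ is a negative multiple of $\alpha^2$. Hence $a_0$ and $\rho_1$ are positive multiples of $\alpha$, and $a_0^2-\gamma$ is a positive multiple of $\alpha^2$.

The second page is $\Tor^{R_n}_\bullet(H^\bullet(W),\QQ[\alpha])$. By Lemma~\ref{lem:W}, it is $\QQ$ for $k=0$ and $\QQ[\alpha]/(\alpha^2)$ for $k=1$, concentrated in $\Tor_0$. For $k=2$ we use
$$
0\to R_n/(\rho_1,\rho_2)\xrightarrow{\ a_0\ }H^\bullet(W)\to R_n/(a_0)\to0 .
$$
The right hand term contributes only $\Tor_0=\QQ$. The left hand term contributes the Koszul homology of $\rho_1,\rho_2$ on $\QQ[\alpha]$, shifted in degree by one. Before the shift, this homology is $\QQ$ in $\Tor_0$ of degree $0$ and $\QQ$ in $\Tor_1$ of degree $2$. Thus $\Tor_0=\QQ[\alpha]/(\alpha^2)$, and $\Tor_1$ is one dimensional of degree $3$. In every case there are no further differentials, and shifting by $n-1$ gives the proposition.
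\end{proof}

\subsection{The unstable classes}

We can now assemble the two calculations.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $n=n_*$, and consider the long exact sequence
$$
\cdots\to\sH^i(Y^*,K^{\leq4})\to\sH^i(Y,K^{\leq4})\to\sH^i(Y^\circ,K^{\leq4})\to\sH^{i+1}(Y^*,K^{\leq4})\to\cdots.
$$
The even classes of Proposition~\ref{prop:closed} come from $K^0$. Their images in $\sH^\bullet(Y,K^{\leq4})$ therefore lie in the image of $H^\bullet(Y)$, which is a quotient of $R$ by Lemma~\ref{lem:B}. The map $R\to\sH^\bullet(Y,K^{\leq4})$ kills $J$, by \eqref{eq:thom} for $j=1$. It therefore vanishes in polynomial degrees at least $3$. Since $n-1\geq3$, the even classes map to zero. They must cancel the odd classes of Proposition~\ref{prop:open} with $m=n-1$ and, if $k_*\geq1$, with $m=n$.

For degree reasons, no other connecting map is nonzero. We are left with the classes in degrees $0,2,4$, and with $\QQ(-m)$ in degree $2m-1$ for the following values of $m$:
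$$
\begin{array}{c|c|c|c}
k_*&g&m&3m-g\\\hline
0&3n-2&n,\ n+1&2,\ 5\\
1&3n&n+1&3\\
2&3n+2&n+1,\ n+2&1,\ 4
\end{array}
$$
The second column comes from \eqref{eq:g}. In each case these are exactly the integers with $g<3m\leq g+5$. The theorem now follows from Corollary~\ref{cor:reduction}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hur}]
Rationally, $\Hur_g\to\T_g$ is a $3$-sphere bundle whose Euler class is a nonzero multiple of $\gamma$. By Lemma~\ref{lem:A} and the proof above, $\gamma$ spans $H^4(\T_g)$. By Theorem~\ref{thm:main}, multiplication by $\gamma$ kills every class of positive degree, as long as the product has degree below $3g/4+3$. The Gysin sequence gives the result.
\end{proof}

\begin{remark}
Genus $5$ lies outside the hypothesis of Theorem~\ref{thm:main}, but it offers a consistency check. There the rule $g<3m\leq g+5$ gives $m=2$ and $m=3$. The first value has the same weight as $\kappa_1^2$, which vanishes in this genus. The second predicts $\QQ(-3)$ in degree $5$. This agrees with Zheng's calculation \cite{Zheng5}, in which the cohomology of $\T_5$ below degree $12$ is $\QQ$, $\QQ(-1)$, $\QQ(-3)$ in degrees $0,2,5$.
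\end{remark}

\begin{thebibliography}{EVW16}

\bibitem[Ahl25]{Ahlqvist} V.~Ahlqvist, \emph{On the counting function of cubic function fields}, preprint, 2025.

\bibitem[AB83]{AB} M.~F.~Atiyah and R.~Bott, \emph{The Yang--Mills equations over Riemann surfaces}, Philos. Trans. Roy. Soc. London Ser. A \textbf{308} (1983).

\bibitem[BST13]{BST} M.~Bhargava, A.~Shankar, and J.~Tsimerman, \emph{On the Davenport--Heilbronn theorems and second order terms}, Invent. Math. \textbf{193} (2013).

\bibitem[BTT24]{BTT} M.~Bhargava, T.~Taniguchi, and F.~Thorne, \emph{Improved error estimates for the Davenport--Heilbronn theorems}, Math. Ann. \textbf{389} (2024).

\bibitem[CL22]{CL} S.~Canning and H.~Larson, \emph{Chow rings of low-degree Hurwitz spaces}, J. Reine Angew. Math. \textbf{789} (2022).

\bibitem[CE96]{CE} G.~Casnati and T.~Ekedahl, \emph{Covers of algebraic varieties I}, J. Algebraic Geom. \textbf{5} (1996).

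\bibitem[Cha23]{Chang} K.~Chang, \emph{Hurwitz spaces, Nichols algebras, and Igusa zeta functions}, preprint, 2023.

\bibitem[EVW16]{EVW} J.~Ellenberg, A.~Venkatesh, and C.~Westerland, \emph{Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields}, Ann. of Math. \textbf{183} (2016).

\bibitem[Kur25]{Kural} M.~Kural, \emph{The geometry of secondary terms in arithmetic statistics}, preprint, 2025.

\bibitem[LL25]{LL} A.~Landesman and I.~Levy, \emph{Homological stability for Hurwitz spaces and applications}, preprint, 2025.

\bibitem[LO08]{LO} Y.~Laszlo and M.~Olsson, \emph{The six operations for sheaves on Artin stacks I, II}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{107} (2008).

\bibitem[Mir85]{Miranda} R.~Miranda, \emph{Triple covers in algebraic geometry}, Amer. J. Math. \textbf{107} (1985).

\bibitem[PV15]{PV} A.~Patel and R.~Vakil, \emph{On the Chow ring of the Hurwitz space of degree three covers of $\PP^1$}, preprint, 2015.

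\bibitem[Rob01]{Roberts} D.~P.~Roberts, \emph{Density of cubic field discriminants}, Math. Comp. \textbf{70} (2001).

\bibitem[TT13]{TT} T.~Taniguchi and F.~Thorne, \emph{Secondary terms in counting functions for cubic fields}, Duke Math. J. \textbf{162} (2013).

\bibitem[Tom05]{Tommasi} O.~Tommasi, \emph{Rational cohomology of the moduli space of genus 4 curves}, Compos. Math. \textbf{141} (2005).

\bibitem[Tot99]{Totaro} B.~Totaro, \emph{The Chow ring of a classifying space}, Proc. Sympos. Pure Math. \textbf{67} (1999).

\bibitem[Vas99]{Vassiliev} V.~A.~Vassiliev, \emph{How to calculate homology groups of spaces of nonsingular algebraic projective hypersurfaces}, Proc. Steklov Inst. Math. \textbf{225} (1999).

\bibitem[Zha13]{Zhao} Y.~Zhao, \emph{On sieve methods for varieties over finite fields}, Ph.D. thesis, University of Wisconsin--Madison, 2013.

\bibitem[Zhe23]{Zheng5} A.~Zheng, \emph{Rational cohomology of the moduli space of trigonal curves of genus 5}, Manuscripta Math. (2023).

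\bibitem[Zhe24]{Zheng} A.~Zheng, \emph{Stable cohomology of the moduli space of trigonal curves}, Int. Math. Res. Not. IMRN (2024).

\end{thebibliography}

\end{document}
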